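\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\pa}{\partial}
\newcommand{\qq}{\mathfrak q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Cauchy horizon instability for every localized wave]{Instability of the Kerr--Newman Cauchy horizon for every localized scalar wave}
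\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study scalar waves of arbitrary mass and charge on a subextremal Kerr--Newman black hole with a Cauchy horizon. The linear form of strong cosmic censorship asserts that generic localized initial data produce a wave that is singular at the Cauchy horizon. Its known proofs leave an undetermined set of exceptional data. We show that this set is trivial. Every nonzero smooth datum with compact support in the exterior region produces a wave which, near each cross-section of the Cauchy horizon, is neither H\"older continuous nor of class $W^{1,p}$ for any $p>1$. We also show that no such wave decays exponentially along the event horizon or at any fixed exterior radius. The proof needs neither decay estimates nor mode stability. It rests on a memory effect: the far region acts on the wave through a multiplier with a branch point in the frequency, and regularity at the Cauchy horizon forbids this branching. The other ingredients are separation of variables, a monodromy computation and the propagation of analytic singularities.
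\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Let $M>0$ and $a,Q\in\R$ satisfy $0<a^2+Q^2<M^2$, and set
\[
\Delta=r^2-2Mr+a^2+Q^2=(r-r_+)(r-r_-),\qquad 0<r_-<r_+,\qquad \rho^2=r^2+a^2\cos^2\theta .
\]
In Boyer--Lindquist coordinates, the Kerr--Newman metric and its electromagnetic potential are
\begin{gather*}
g=-\frac{\Delta}{\rho^2}(dt-a\sin^2\theta\,d\phi)^2+\frac{\rho^2}{\Delta}dr^2+\rho^2d\theta^2+\frac{\sin^2\theta}{\rho^2}\big((r^2+a^2)d\phi-a\,dt\big)^2,\\
A=-\frac{Qr}{\rho^2}(dt-a\sin^2\theta\,d\phi).
\end{gather*}
This family contains the Kerr ($Q=0$) and Reissner--Nordstr\"om ($a=0$) black holes. We fix a charge $q\in\R$ and a mass $\mu\geq0$. On the exterior region $\cE=\R_t\times(r_+,\infty)_r\times\Sp$ we consider the initial value problem
\begin{equation}\label{ivp}
\left\{
\begin{aligned}
&(\nabla-iqA)^2\psi-\mu^2\psi=0\quad\text{in }\cE,\\
&(\psi,\pa_t\psi)|_{t=0}=(f_0,f_1),\qquad f_0,f_1\in C_c^\infty\big((r_+,\infty)\times\Sp\big).
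\end{aligned}
\right.
\end{equation}
For $q=\mu=0$ this is the wave equation $\Box_g\psi=0$. The solution crosses the event horizon $r=r_+$ and stays smooth before the Cauchy horizon $r=r_-$, across which the metric extends analytically. We address the following problem.

\medskip
\textbf{(P)} Find all data $(f_0,f_1)$ for which $\psi$ remains regular, for instance of class $H^1$, near a cross-section of the Cauchy horizon.
\medskip

The Cauchy horizon is the boundary of the region determined by the initial data. Penrose \cite{Pe} observed that radiation is infinitely blue-shifted there, and the strong cosmic censorship conjecture predicts that generic perturbations turn it into a singularity. The linear model of the formulation due to Christodoulou \cite{Ch} states that generic solutions of \eqref{ivp} fail to be in $H^1_{\rm loc}$ at $r=r_-$. Problem \textbf{(P)} asks which perturbations, if any, escape.

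The linear instability has been studied since \cite{Mc,CH}. For $q=\mu=0$, Luk and Oh \cite{LO} proved the $H^1_{\rm loc}$ blow-up on Reissner--Nordstr\"om for generic compactly supported data; see also \cite{Gl,LOS}. On Kerr, Dafermos and Shlapentokh-Rothman \cite{DS} constructed singular solutions by scattering theory. Luk and Sbierski \cite{LS} derived the blow-up from polynomial upper and lower bounds on the event horizon. The sharp form of Price's law \cite{Hi2,AAG} then led to the generic statement, which was completed by Ma and Zhang \cite{MZ}. For massive or charged fields on spherically symmetric backgrounds we refer to \cite{KV,PSV}. Massive fields on Kerr can grow exponentially in the exterior \cite{Sh}, so that no general decay theory is available for them.

The criteria for compactly supported data in these works rest on a polynomial lower bound for the late-time tail. This bound holds when a certain coefficient, linear in the data, does not vanish. It says nothing about the infinite dimensional space of data on which that coefficient does vanish. To our knowledge, \textbf{(P)} has remained open even for $\Box_g\psi=0$ on Reissner--Nordstr\"om. For massive fields on rotating black holes we do not know of a proof even of the generic statement.

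The goal of this article is to solve \textbf{(P)} for all the parameters above: the only such datum is zero. Our guiding idea comes from the work of Kian, Rezig and Uhlmann \cite{KRU} on an inverse problem for waves with fractional attenuation. They use the fact that a function which vanishes on a short final time interval, together with its fractional derivative $\pa_t^\alpha$, has vanished at all earlier times. Their proof produces an identity between an entire function of the Laplace variable $p$ and an expression containing $p^\alpha$, and takes the jump across the branch cut. Equation \eqref{ivp} is local. However, eliminating the far region $r>r_2$ produces a boundary condition at $r=r_2$ which is nonlocal in time. We show that its multiplier always has a branch point, so that it can play the role of $p^\alpha$. Regularity on an arbitrarily short piece of the Cauchy horizon plays the role of the short time interval.

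Section~\ref{s2} contains the statements. In Section~\ref{s3} we treat the forward problem and prove a lemma on supports. In Section~\ref{s4} we construct the separated solutions against which the wave is tested. The theorems are proved in Section~\ref{s5}, and the memory property of the far region, Theorem~\ref{memory}, is proved in the Appendix.

\section{Main results}\label{s2}

We first introduce coordinates that are regular at the horizons. Put $\qq=qQ$. After multiplication by $\rho^2$, the equation in \eqref{ivp} reads $P\psi=0$, where (see \cite{Ca})
\begin{gather*}
P=\pa_r\Delta\pa_r-\Delta^{-1}X^2+B-\mu^2\rho^2,\\
X=(r^2+a^2)\pa_t+a\pa_\phi+i\qq r,\qquad B=\Delta_{\Sp}+2a\pa_t\pa_\phi+a^2\sin^2\theta\,\pa_t^2,
\end{gather*}
and $\Delta_{\Sp}$ is the Laplacian of the unit sphere. Let $\kappa_\pm=(r_+-r_-)/(2(r_\pm^2+a^2))$. For $r>r_-$, $r\neq r_+$, define
\begin{gather*}
r_*=r+\frac{\log|r-r_+|}{2\kappa_+}-\frac{\log(r-r_-)}{2\kappa_-},\qquad
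r^\sharp=\frac{a}{r_+-r_-}\log\frac{|r-r_+|}{r-r_-},\\
h=\qq\,\frac{r_+\log|r-r_+|-r_-\log(r-r_-)}{r_+-r_-}.
\end{gather*}
Their derivatives are $(r^2+a^2)/\Delta$, $a/\Delta$ and $\qq r/\Delta$. The ingoing and outgoing coordinates and gauges are
\begin{equation}\label{coord}
v=t+r_*,\quad \phi_+=\phi+r^\sharp,\quad \psi_+=e^{-ih}\psi;\qquad\quad
u=t-r_*,\quad \phi_-=\phi-r^\sharp,\quad \psi_-=e^{ih}\psi .
\end{equation}
These changes replace $\pa_r$ by $\pa_r\pm X/\Delta$. Hence $P$ becomes
\begin{equation}\label{Ppm}
P_\pm=\pa_r\Delta\pa_r\pm(\pa_rX+X\pa_r)+B-\mu^2\rho^2,
\end{equation}
where $(t,\phi)$ is replaced in $X$ and $B$ by $(v,\phi_+)$, respectively $(u,\phi_-)$. The coefficients of $P_\pm$ are smooth at $r=r_+$ and at $r=r_-$.

The manifold $\cM=\R_v\times(r_-,\infty)\times\Sp$ consists of $\cE$, the event horizon $\{r=r_+\}$ and the black hole interior $\{r_-<r<r_+\}$. In the interior we also use the outgoing coordinates, given by $u=v-2r_*$, $\phi_-=\phi_+-2r^\sharp$ and $\psi_-=e^{2ih}\psi_+$. The \emph{Cauchy horizon} is the boundary $\{r=r_-,\ u\in\R\}$ in these coordinates. It is reached as $v\to+\infty$.

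Let $\tau=v-r$. For $F\in C_c^\infty(\cM)$, the \emph{forward solution} with source $F$ is the smooth solution of
\begin{equation}\label{fwd}
P_+\psi_+=F\quad\text{in }\cM,\qquad \psi_+=0\quad\text{for }\tau\ll0 .
\end{equation}
A solution $\psi$ of \eqref{ivp} is continued into the black hole as follows. Fix $\chi\in C^\infty(\R)$ equal to $0$ for $t\leq0$ and to $1$ for $t\geq1$, and take the forward solution with source
\begin{equation}\label{cut}
F=e^{-ih}P\big(\chi(t)\psi\big).
\end{equation}
By Lemma~\ref{l1}, it equals $e^{-ih}\chi\psi$ in $\cE$.

\begin{definition}
A forward solution is \emph{regular at the Cauchy horizon} if there are a nonempty bounded open interval $I$, a number $\beta\in(0,1]$ and $\psi_0\in L^1(I\times\Sp)$ such that, in the outgoing coordinates,
\begin{equation}\label{reg}
\|\psi_-(\cdot,r,\cdot)-\psi_0\|_{L^1(I\times\Sp)}=O\big((r-r_-)^\beta\big),\qquad r\downarrow r_- .
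\end{equation}
\end{definition}

This is a weak requirement, and $I$ may be arbitrarily short. It holds if the restriction of $\psi_-$ to $I\times(r_-,r_-+\varepsilon)\times\Sp$ is H\"older continuous, or lies in $W^{1,p}$ with $p>1$, or lies in $H^s$ with $s>1/2$. Indeed, in each case $r\mapsto\psi_-(\cdot,r,\cdot)$ is H\"older continuous with values in $L^1(I\times\Sp)$, by the Sobolev embedding in the single variable $r$.

Our first result answers \textbf{(P)}.

\begin{thm}\label{t1}
Let $0<a^2+Q^2<M^2$, $q\in\R$ and $\mu\geq0$. If $(f_0,f_1)\neq(0,0)$, then the solution of \eqref{ivp} is not regular at the Cauchy horizon.

In particular, every sphere $\{r=r_-,\ u=u_0\}$ contains a point with the following property. On the part $r>r_-$ of any neighborhood of this point, $\psi_-$ belongs to none of the spaces $C^{0,\beta}$, $W^{1,p}$, $H^s$ with $\beta>0$, $p>1$, $s>1/2$.
\end{thm}

Theorem~\ref{t1} removes the word ``generic'' from the $H^1_{\rm loc}$ instability for data supported in the exterior, and it covers all masses and charges at once. By linearity, it is also a uniqueness result for an inverse problem: the singularity of the wave on an arbitrarily short piece of the Cauchy horizon, taken modulo H\"older functions, determines the initial data.

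The conclusion is close to optimal. For $q=\mu=0$ on Kerr and on Reissner--Nordstr\"om, solutions extend continuously to the Cauchy horizon \cite{Fr1,Fr2,Hi1}. Asymptotic flatness is essential, since with a positive cosmological constant the solutions do have regularity above $H^{1/2}$ there \cite{HV}.

Our second result allows the perturbation to cross the event horizon. After a cutoff in $\tau$, it applies to all smooth compactly supported Cauchy data on the spacelike hypersurface $\{\tau=0\}$ of $\cM$.

\begin{thm}\label{t2}
Let $r_2>r_+$ and let $F\in C_c^\infty(\cM)$ be supported in $\{r<r_2\}$. If the solution of \eqref{fwd} is regular at the Cauchy horizon, then it vanishes identically in $\{r\geq r_2\}$.
\end{thm}

Thus a wave is singular as soon as any part of it reaches the far region. Nonzero waves that never do so exist, for example those generated inside the black hole. We make no claim about their regularity.

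The same argument shows that every localized wave has a late-time tail.

\begin{thm}\label{t3}
Let $F$ and $r_2$ be as in Theorem~\ref{t2}. Assume that, for some $r_\star\geq r_+$ and $\varepsilon>0$, the solution of \eqref{fwd} satisfies
\begin{equation}\label{dec}
\|\psi_+(v,r_\star,\cdot)\|_{L^1(\Sp)}=O(e^{-\varepsilon v}),\qquad v\to+\infty .
\end{equation}
Then it vanishes identically in $\{r\geq r_2\}$. If $\psi_+$ comes from a solution of \eqref{ivp}, then $f_0=f_1=0$.
\end{thm}

Several ingredients of the proofs have a history. The link between tails and a branch cut is classical in the physics literature, see Leaver \cite{Le}. Our monodromy computation is related to the renormalized angular momentum of \cite{MST} and to the approach of \cite{CLMR}. The use of a nonvanishing interior transmission coefficient goes back to \cite{Mc,CH} and is central in \cite{DS,KS,LOS}. Combining Holmgren's theorem with the propagation of analytic singularities is due to H\"ormander \cite{Ho71}. What is new is to use the branching, as in \cite{KRU}, as an exact uniqueness principle instead of computing a leading term. For this reason a crude exponential bound is the only estimate we need.

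\begin{rem}
Our results concern the linear equation, and they give a singular point on each cross-section. We do not prove in general that all points of the Cauchy horizon are singular. This does follow when $a=0$ and the data contain finitely many spherical harmonics. On a finite dimensional space of such functions, the $L^1$ norms over $\Sp$ and over a nonempty open subset are equivalent, so the local version of \eqref{reg} implies \eqref{reg}.
\end{rem}

\section{Preliminary properties}\label{s3}

We will use repeatedly that
\begin{equation}\label{ineq}
r^2+a^2-\Delta=2Mr-Q^2\geq r_-^2+a^2>0,\qquad r\geq r_- .
\end{equation}

\subsection{Forward problem}

\begin{lem}\label{l1}
\emph{(i)} Problem \eqref{ivp} has a unique smooth solution in $\cE$. Its support meets each slab $\{|t|\leq T\}$ in a compact subset of $\cE$, and meets $\{t=0\}$ in the support of the data.

\emph{(ii)} For $F\in C_c^\infty(\cM)$, problem \eqref{fwd} has a unique smooth solution. There are $C,\gamma>0$ such that this solution and its derivatives of order at most two, in the coordinates $(\tau,x)$ with $x=r\vartheta$, $\vartheta\in\Sp$, are bounded on $\cM$ by $Ce^{\gamma\tau}$.

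\emph{(iii)} If $\psi$ solves \eqref{ivp} and $F$ is given by \eqref{cut}, then $F\in C_c^\infty(\cE)$ and $\psi_+=e^{-ih}\chi\psi$ in $\cE$.
\end{lem}

\begin{proof}
(i) In $\cE$ we have $r>M>|a|$, so \eqref{ineq} gives $a^2\Delta<\frac12(r^2+a^2)^2$. Therefore
\[
\rho^2g^{-1}(dt+s\,dr_*,dt+s\,dr_*)=(s^2-1)\frac{(r^2+a^2)^2}{\Delta}+a^2\sin^2\theta<0,\qquad |s|\leq 2^{-1/2}.
\]
Hence $t$ is a time function and $|dr_*/dt|\leq\sqrt2$ along causal curves. Since $r_*$ maps $(r_+,\infty)$ onto $\R$, the level sets of $t$ are Cauchy hypersurfaces of $\cE$. The claims follow from the standard existence and domain of dependence theorems.

(ii) From \eqref{Ppm} and \eqref{ineq} we find, for $r\geq r_-$,
\[
\rho^2g^{-1}(d\tau,d\tau)=\Delta-2(r^2+a^2)+a^2\sin^2\theta\leq-\rho^2,\qquad
\rho^2g^{-1}(d\tau,dr)=r^2+a^2-\Delta>0,
\]
and $\rho^2g^{-1}(dr,dr)=\Delta$. So $\tau$ is a time function, and $r$ decreases along future directed causal curves in the interior. In particular the event horizon can only be crossed inwards, and a past directed causal curve starting in $\cM$ stays away from $r=r_-$.

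In the coordinates $(\tau,x)$, the coefficients of $\rho^{-2}P_+$ are independent of $\tau$ and bounded with all their derivatives on $|x|\geq r_-$. The principal part tends to the flat wave operator as $|x|\to\infty$. Extend the lapse, the shift, the spatial metric and the lower order coefficients smoothly to $|x|<r_-$. This gives a uniformly hyperbolic operator on $\R\times\R^3$ with time independent coefficients. Its forward solution with source $\rho^{-2}F$ grows at most exponentially in each $H^k(\R^3)$, together with its time derivatives, by the energy estimate and Gronwall's inequality. The restriction to $\cM$ solves \eqref{fwd}, and the Sobolev embedding gives the bound. Uniqueness follows from the domain of dependence theorem and the property of past directed curves noted above.

(iii) The source is supported in $\supp\psi\cap\{0\leq t\leq1\}$, which is compact by (i). The forward solution is supported in the causal future of this set, so it vanishes in $\cE\cap\{t<0\}$. The claim follows from uniqueness in $\cE$.
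\end{proof}

\subsection{Intermediate results}

We recall two facts about the analytic wave front set $WF_A(w)$ of a distribution $w$. Its projection to the base is contained in $\supp w$.
\begin{enumerate}
\item[(a)] Let $\Phi$ be smooth and real with $d\Phi(x_0)\neq0$. If $x_0\in\supp w$ and the restriction of $\Phi$ to $\supp w$ has a local extremum at $x_0$, then $(x_0,\pm d\Phi(x_0))\in WF_A(w)$. See \cite[Theorem 8.5.6]{Ho}.
\item[(b)] Let $P$ have analytic coefficients and a real principal symbol $p$, with $\pa_\xi p\neq0$ where $p=0$ and $\xi\ne0$. If $Pw=0$, then $WF_A(w)$ is contained in $\{p=0\}$ and is invariant under the Hamilton flow of $p$. See \cite[Theorem 8.6.1]{Ho} and \cite{Ho71,Sj}.
\end{enumerate}

\begin{lem}\label{l2}
Let $Pw=0$ in $\cE$ and let $\varphi\in C^\infty(\R;\R)$. Assume that the restriction of $r+\varphi(t)$ to $\supp w$ has a local extremum at a point $x_0$, and put $s=\varphi'(t(x_0))$. Then $s\neq0$, and $\supp w$ contains a curve along which $r\to\infty$ and $t\to-\sgn(s)\infty$.
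\end{lem}

\begin{proof}
The operator $P$ has analytic coefficients in $\cE$. Up to sign, its principal symbol is
\[
p=\Delta\xi_r^2-\frac{((r^2+a^2)\xi_t+a\xi_\phi)^2}{\Delta}+\mathcal C,\qquad
\mathcal C=|\xi_{\Sp}|^2+2a\xi_t\xi_\phi+a^2\sin^2\theta\,\xi_t^2 .
\]
By (a) and (b), the covector $dr+s\,dt$ at $x_0$ is characteristic, which forces $s\neq0$. Moreover, the bicharacteristic through it projects into $\supp w$.

The functions $\xi_t$, $\xi_\phi$ and $\mathcal C$ Poisson commute with $p$. On this bicharacteristic they equal $s$, $0$ and $a^2s^2\sin^2\theta_0$, where $\theta_0=\theta(x_0)$. Then $p=0$ and \eqref{ineq} give
\[
(\Delta\xi_r)^2=s^2\big((r^2+a^2)^2-a^2\Delta\sin^2\theta_0\big)\geq s^2r^4 .
\]
Since $\xi_r=1$ initially, $\dot r=2\Delta\xi_r\geq2|s|r^2$ along the flow. The covector and $dt/dr$ stay bounded as long as $r\geq r(x_0)$ stays bounded, so $r\to\infty$. Finally,
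\[
\dot t=-2s\Big(\frac{(r^2+a^2)^2}{\Delta}-a^2\sin^2\theta\Big),
\]
so that $dt/dr\to-\sgn(s)$ as $r\to\infty$.
\end{proof}

\section{Construction of separated solutions}\label{s4}

We separate variables for complex frequencies $\omega$ close to the real and imaginary axes. On both axes $\omega^2$ is real, and the angular problem is self-adjoint.

\subsection{Angular part}\label{s41}

Fix $m\in\Z$. On the subspace of $L^2(\Sp)$ of functions of the form $S(\theta)e^{-im\phi}$, the operators $-\Delta_{\Sp}+z\cos^2\theta$ form a self-adjoint holomorphic family of type (A) with compact resolvent. By \cite[Chapter VII, Theorem 3.9]{Ka}, there are eigenvalues $\Lambda_\ell(z)$ and eigenfunctions $Y_\ell(z)$, $\ell\geq|m|$, with the following properties. Each of them is holomorphic in a complex neighborhood of $\R$, which may depend on $\ell$. For real $z$, the $Y_\ell(z)$ form an orthonormal basis of this subspace and $\Lambda_\ell(z)$ is real. Finally $\Lambda_\ell(0)=\ell(\ell+1)$. By elliptic regularity, $Y_\ell$ is holomorphic with values in $C^\infty(\Sp)$.

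Now fix $\ell$ and $\delta\in(0,\kappa_+]$, and put
\begin{equation}\label{lambda}
Y(\omega)=Y_\ell\big(a^2(\mu^2-\omega^2)\big),\qquad
\lambda(\omega)=\Lambda_\ell\big(a^2(\mu^2-\omega^2)\big)+a^2\omega^2-2am\omega .
\end{equation}
These functions are holomorphic on a connected open set $\cD$ such that
\[
\R\cup i[0,\infty)\subset\cD\subset\{\im\omega>-\delta\}.
\]
A direct computation gives
\begin{equation}\label{ang}
(B-\mu^2a^2\cos^2\theta)\big(e^{i\omega v}Y(\omega)\big)=-\lambda(\omega)\,e^{i\omega v}Y(\omega).
\end{equation}

\subsection{Radial part}

For $\omega\in\cD$ let
\[
K(r)=\omega(r^2+a^2)-am-\qq r,\qquad E(r)=\exp\big(i(\omega r_*-mr^\sharp-h)\big),
\]
so that $E'=iKE/\Delta$. We have
\begin{equation}\label{E}
|E|^{-2}\asymp|r-r_+|^{\im\omega/\kappa_+}\ \text{ near }r_+,\qquad
|E|^{2}\asymp(r-r_-)^{\im\omega/\kappa_-}\ \text{ near }r_-,
\end{equation}
locally uniformly in $\omega$. Define
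\[
L=\pa_r\Delta\pa_r+\frac{K^2}{\Delta}-\mu^2r^2-\lambda,\qquad
L^\pm=E^{\pm1}LE^{\mp1}=\pa_r\Delta\pa_r\mp i(\pa_rK+K\pa_r)-\mu^2r^2-\lambda .
\]
The operators $L^+$ and $L^-$ have polynomial coefficients, and they satisfy Green's identity
\begin{equation}\label{green}
yL^+U-UL^-y=\pa_r[U,y],\qquad [U,y]:=\Delta(yU'-Uy')-2iKyU .
\end{equation}
At a point where $\Delta\neq0$, the values of $[U,y]$ for two functions $y$ give a linear system for $(U,U')$. Its determinant is $\pm\Delta^2$ times the Wronskian of these two functions.

\begin{lem}\label{l3}
There are solutions $y_0,y_1,y_-$ of $L^-y=0$, depending meromorphically on $\omega\in\cD$, such that
\begin{itemize}
\item $y_0$ is smooth on $(r_-,\infty)$ and $y_0(r_+)=1$;
\item $y_1=E^{-2}\tilde y$ for $r\neq r_+$, where $\tilde y$ is smooth on $(r_-,\infty)$ and $\tilde y(r_+)=1$;
\item $y_-$ is smooth on $[r_-,r_+)$ and $y_-(r_-)=1$.
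\end{itemize}
For fixed $r>r_+$, neither $y_1(r)$ nor the Wronskian of $y_0,y_1$ at $r$ vanishes identically in $\omega$. For fixed $r\in(r_-,r_+)$, the Wronskian of $y_-,y_1$ at $r$ does not vanish identically in $\omega$.
\end{lem}

\begin{proof}
The points $r_\pm$ are regular singular points of both $L^+$ and $L^-$. In the recursion for a power series solution of $L^\pm y=0$ at $r_j\in\{r_-,r_+\}$, the $n$-th coefficient, $n\geq1$, is multiplied by
\[
n\big(n\Delta'(r_j)\mp2iK(r_j)\big).
\]
This is a nonconstant affine function of $\omega$ without real zeros. The Frobenius method \cite[Chapter 5]{Ol} therefore gives a solution that is analytic at $r_j$, equals $1$ there, and is meromorphic in $\omega$ without real poles. It continues along the real axis up to the other singular point, or to infinity. This yields $y_0$ and $y_-$ from $L^-$, and $\tilde y$ from $L^+$. Since $L^-E^{-2}=E^{-2}L^+$, we have $L^-y_1=0$.

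For real $\omega$, the operator $L$ is real and $|E|=1$. The flux $\Delta\im(\overline RR')$ of a solution of $LR=0$ is then constant on each interval where $\Delta\neq0$. Letting $r\to r_+$ or $r\to r_-$, we find that the fluxes of
\[
Ey_0,\qquad Ey_1=E^{-1}\tilde y,\qquad Ey_-
\]
are $K(r_+)$, $-K(r_+)$ and $K(r_-)$ respectively. For large positive $\omega$, both $K(r_+)$ and $K(r_-)$ are positive. A solution with nonzero flux has no zeros, and two solutions with fluxes of opposite signs are independent. This proves the last claims.
\end{proof}

\subsection{Separated solutions for the main results}

For a function $\Psi$ on $\cM$ we set, whenever the integral converges,
\[
\cT\Psi(\omega,r)=\int_{\R\times\Sp}e^{i\omega v}\,Y(\omega,\vartheta)\,\Psi(v,r,\vartheta)\,dv\,d\vartheta .
\]
Under this transform $X$ becomes $-iK$, and $B$ is its own transpose. So \eqref{Ppm} and \eqref{ang} give $\cT P_+\Psi=L^+\cT\Psi$ when the integrations by parts are allowed.

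Let $\psi_+$ solve \eqref{fwd}, and put $U=\cT\psi_+$ and $\hat F=\cT F$. The function $\hat F$ is holomorphic in $\omega\in\cD$, and smooth and compactly supported in $r$. By Lemma~\ref{l1}, for $\omega\in i(\gamma,\infty)$ the function $U$ is of class $C^2$ on $(r_-,\infty)$ and
\begin{equation}\label{ode}
L^+U=\hat F .
\end{equation}
Since $v=\tau+r$, we also have $|U(i\xi,r)|\leq C_\xi e^{-\xi r}$. As $r_*=r+O(\log r)$, it follows that
\begin{equation}\label{poly}
E^{-1}U\ \text{ is polynomially bounded as $r\to\infty$, for each }\omega\in i(\gamma,\infty).
\end{equation}

We call a function of $\omega\in i(\gamma,\infty)$ \emph{continuable} if it agrees, outside a discrete set, with a meromorphic function on $\cD$. Since $\cD$ is connected, the continuable functions form a field. The identities below are understood away from the poles of $y_0$, $y_1$ and $y_-$.

By \eqref{E}, for $\omega\in i(\gamma,\infty)$ both $y_1$ and $\Delta y_1'$ tend to $0$ as $r\to r_+$. Thus \eqref{green} and \eqref{ode} yield
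\begin{align}
[U,y_1](r)&=\int_{r_+}^r\hat Fy_1\,ds, && r\neq r_+,\label{id1}\\
[U,y_0](r)&=[U,y_0](r')+\int_{r'}^r\hat Fy_0\,ds, && r,r'>r_- .\label{id0}
\end{align}
Both integrals are meromorphic on $\cD$. For the first one this uses \eqref{E} and $\delta\leq\kappa_+$. Hence $[U,y_1](r)$ is always continuable, and $[U,y_0]$ is continuable at every radius as soon as it is continuable at one.

\section{Proof of the main results}\label{s5}

\subsection{Transfer of data}

We first show that regularity on a short piece of the Cauchy horizon continues one functional of $U$ across the real axis. Fix $r_0\in(r_-,r_+)$ such that $F=0$ for $r\leq r_0$.

\begin{lem}\label{l4}
Assume that \eqref{reg} holds and that $\delta\leq\beta\kappa_-$. Then $[U,y_-](r_0)$ is continuable.
\end{lem}

\begin{proof}
Choose $\zeta\in C^\infty(\R)$ with $\supp\zeta'\subset I$, equal to $1$ to the left of $I$ and to $0$ to the right of $I$. For $r_-<r\leq r_0$ put
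\[
U_\zeta=\cT\big(\zeta(u)\psi_+\big),\qquad G=\cT\big([P_+,\zeta(u)]\psi_+\big),\qquad u=v-2r_* .
\]
For fixed $r$ both integrands have compact support in $v$. So $U_\zeta$ and $G$ are holomorphic on $\cD$, and $L^+U_\zeta=G$.

\textbf{Step 1.} Let $\omega\in i(\gamma,\infty)$. The function $(1-\zeta)\psi_+$ is supported in $v\geq\inf I+2r_*$, and $r_*\to+\infty$ as $r\downarrow r_-$. Moreover $\Delta\pa_r(\zeta(u))=-2(r^2+a^2)\zeta'(u)$ is bounded. Lemma~\ref{l1} then gives
\[
|U-U_\zeta|+|\Delta\pa_r(U-U_\zeta)|\leq C\int_{\inf I+2r_*}^\infty e^{(\gamma-\im\omega)v}\,dv\longrightarrow0,\qquad r\downarrow r_- .
\]
So $[U-U_\zeta,y_-](r)\to0$. Since $[U,y_-]$ is constant on $(r_-,r_0]$, Green's identity for $U_\zeta$ gives
\begin{equation}\label{step1}
[U,y_-](r_0)=[U_\zeta,y_-](r_0)-\lim_{r\downarrow r_-}\int_r^{r_0}Gy_-\,ds .
\end{equation}

\textbf{Step 2.} We compute $G$ in the outgoing coordinates. By \eqref{coord}, for any function $\Psi$,
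\[
e^{i\omega v-im\phi_+}\Psi_+=E^2\,e^{i\omega u-im\phi_-}\Psi_- .
\]
By \eqref{Ppm},
\[
[P_-,\zeta(u)]=-2(r^2+a^2)\zeta'(u)\pa_r+D,
\]
where $D$ is a first order operator in the variables $(u,\vartheta)$ only. Its coefficients are smooth up to $r=r_-$ and vanish unless $u\in\supp\zeta'$. Therefore
\[
G=E^2\big((r^2+a^2)\pa_rG_1+G_0\big),
\]
where, with $D^{t}$ the transpose of $D$,
\[
G_1=-2\int_{I\times\Sp}\zeta'(u)e^{i\omega u}Y(\psi_--\psi_0)\,du\,d\vartheta,\qquad
G_0=\int_{I\times\Sp}\psi_-\,D^{t}\big(e^{i\omega u}Y\big)\,du\,d\vartheta .
\]
Subtracting $\psi_0$ in $G_1$ is allowed because $\psi_0$ does not depend on $r$. Both functions are holomorphic on $\cD$. By \eqref{reg}, locally uniformly in $\omega$,
\[
G_1=O\big((r-r_-)^\beta\big),\qquad G_0=O(1).
\]

\textbf{Step 3.} Put $\eta=(r^2+a^2)E^2y_-$ and integrate by parts in \eqref{step1}. For $\omega\in i(\gamma,\infty)$, the boundary term at the lower endpoint tends to $0$ by \eqref{E}. We obtain
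\[
[U,y_-](r_0)=[U_\zeta,y_-](r_0)-\eta(r_0)G_1(r_0)+\int_{r_-}^{r_0}\big(\eta'G_1-E^2y_-G_0\big)\,dr .
\]
By \eqref{E} and $\beta\le1$, the integrand is $O\big((r-r_-)^{\beta-1+\im\omega/\kappa_-}\big)$. This holds locally uniformly on $\cD$, after multiplication by a polynomial in $\omega$ that removes the nearby poles of $y_-$. Since $\im\omega>-\beta\kappa_-$ on $\cD$, the integral converges, and the right-hand side is meromorphic on $\cD$.
\end{proof}

We now carry this information to the far region, where the memory property applies.

\begin{prop}\label{p1}
Let $r_2>r_+$, let $F\in C_c^\infty(\cM)$ be supported in $\{r<r_2\}$, and let $\psi_+$ solve \eqref{fwd}. If \eqref{reg} or \eqref{dec} holds, then $\psi_+=0$ in $\{r\geq r_2\}$.
\end{prop}

\begin{proof}
Take $\delta=\min(\kappa_+,\beta\kappa_-)$ in the first case and $\delta=\min(\kappa_+,\varepsilon)$ in the second. Fix $m$ and $\ell$. We claim that $[U,y_0]$ is continuable at some radius.

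Assume \eqref{reg}. Then $[U,y_-](r_0)$ and $[U,y_1](r_0)$ are continuable, by Lemma~\ref{l4} and \eqref{id1}. By Lemma~\ref{l3} we can solve for $U(r_0)$ and $U'(r_0)$, which are therefore continuable. So is $[U,y_0](r_0)$.

Assume \eqref{dec}. Then the integral defining $U(\omega,r_\star)$ converges and is holomorphic on $\cD$. If $r_\star=r_+$, the claim follows from $[U,y_0](r_+)=-2iK(r_+)U(r_+)$. If $r_\star>r_+$, then $y_1(r_\star)\not\equiv0$, so \eqref{id1} shows that $U'(r_\star)$ is continuable. So is $[U,y_0](r_\star)$.

By \eqref{id1} and \eqref{id0}, both $[U,y_1](r_2)$ and $[U,y_0](r_2)$ are now continuable. By Lemma~\ref{l3}, so are $U(r_2)$ and $U'(r_2)$. Let $R(\omega,\cdot)$ be the solution of $LR=0$ on $(r_+,\infty)$ whose Cauchy data at $r_2$ are the meromorphic continuations of those of $E^{-1}U$. For $\omega\in i(\gamma,\infty)$ outside a discrete set, $R=E^{-1}U$ on $[r_2,\infty)$ by \eqref{ode}. Hence $R$ is polynomially bounded there, by \eqref{poly}.

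Theorem~\ref{memory} gives $R\equiv0$. By continuity, $U(i\xi,r)=0$ for all $\xi>\gamma$ and $r\geq r_2$. This holds for all $m$ and $\ell$, and the corresponding functions $Y(i\xi)$ form an orthonormal basis of $L^2(\Sp)$. Therefore
\[
\int_\R e^{-\xi v}\psi_+(v,r,\vartheta)\,dv=0,\qquad \xi>\gamma,\quad r\geq r_2,\quad \vartheta\in\Sp .
\]
The injectivity of the Laplace transform completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}

It remains to exclude waves which start in the exterior and are entirely absorbed by the black hole.

\begin{prop}\label{p2}
If a solution $\psi$ of \eqref{ivp} vanishes in $\{t\geq1,\ r\geq r_2\}$ for some $r_2$, then $\psi\equiv0$.
\end{prop}

\begin{proof}
Let $w(t,r,\theta,\phi)=\overline{\psi(-t,r,\theta,-\phi)}$. This transformation changes $X$ into $-X$ and preserves $B$, so $Pw=0$. The data of $w$ are compactly supported, say in $\{r\geq r_1\}$ with $r_1>r_+$, and
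\begin{equation}\label{past}
w=0\quad\text{in }\{t\leq-1,\ r\geq r_2\}.
\end{equation}

\textbf{Step 1.} We show that $w=0$ in $\{t\geq0,\ r<r_1\}$. Otherwise there are a point of $\supp w\cap\{t\geq0\}$ and a number $\varepsilon>0$ such that $\Phi=r+\varepsilon e^t$ is less than $r_1$ at that point. On the set $\{t\geq0,\ \Phi\leq r_1\}$ the variable $t$ is bounded. By Lemma~\ref{l1}(i), $\Phi$ therefore attains its minimum over $\supp w\cap\{t\geq0\}$.

This minimum is less than $r_1$, so it is not attained at $t=0$. It is thus a local minimum of $\Phi$ on $\supp w$. Lemma~\ref{l2}, with $s>0$, gives a curve in $\supp w$ along which $r\to\infty$ and $t\to-\infty$. This contradicts \eqref{past}.

\textbf{Step 2.} By Step 1 and Lemma~\ref{l1}(iii), the forward solution associated with $w$ through \eqref{cut} vanishes at every radius $r_\star\in(r_+,r_1)$. In particular it satisfies \eqref{dec}. Proposition~\ref{p1} shows that $w=0$ in $\{t\geq1,\ r\geq r_3\}$ for some $r_3$. Together with \eqref{past} and Lemma~\ref{l1}(i), this shows that $r$ is bounded on $\supp w$.

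\textbf{Step 3.} Suppose that $w\not\equiv0$. By Step 2 and Lemma~\ref{l1}(i), the function $r-t^2$ attains its maximum over $\supp w$. Lemma~\ref{l2} then shows that $r$ is unbounded on $\supp w$, a contradiction.
\end{proof}

Assume now that the solution of \eqref{ivp} is regular at the Cauchy horizon. Apply Proposition~\ref{p1} to the source \eqref{cut}. By Lemma~\ref{l1}(iii), $\psi$ vanishes in $\{t\geq1,\ r\geq r_2\}$ for some $r_2$. Proposition~\ref{p2} gives $f_0=f_1=0$, which proves the first assertion of Theorem~\ref{t1}.

Suppose that the second assertion fails for some $u_0$. Then every point of the sphere $\{r=r_-,\ u=u_0\}$ has a neighborhood $I_j\times\Omega_j$ in the Cauchy horizon, with $u_0\in I_j$, on which the estimate \eqref{reg} holds with some exponent $\beta_j$. Finitely many $\Omega_j$ cover $\Sp$, and the limits agree on the overlaps. So \eqref{reg} holds with $I=\bigcap_jI_j$ and $\beta=\min_j\beta_j$, contrary to the first assertion. This completes the proof of Theorem~\ref{t1}.

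\subsection{Proof of Theorems \ref{t2} and \ref{t3}}

Theorem~\ref{t2} and the first assertion of Theorem~\ref{t3} are the two cases of Proposition~\ref{p1}. If $\psi_+$ comes from a solution $\psi$ of \eqref{ivp}, then $\psi$ vanishes in $\{t\geq1,\ r\geq r_2\}$ by Lemma~\ref{l1}(iii). Proposition~\ref{p2} gives the second assertion of Theorem~\ref{t3}.

\appendix
\section{Appendix}

We prove here the memory property of the far region. It says that the outgoing condition at infinity cannot be satisfied by a nonzero family of solutions which is single-valued in the frequency. This is our counterpart of the theorem on fractional derivatives in the appendix of \cite{KRU}, and we follow its strategy of comparing the two sides of a branch cut. In contrast with the multiplier $p^\alpha$, the existence of the branch point has to be proved. For $\mu=\qq=0$ it is a consequence of $M\neq0$.

\begin{thm}\label{memory}
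Fix $m$, $\ell$ and $\cD$ as in Section~\ref{s41}, and let $r_2>r_+$. Let $R(\omega,\cdot)$ be a family of solutions of $LR=0$ on $(r_+,\infty)$ whose Cauchy data at $r_2$ are meromorphic in $\omega\in\cD$. Assume that $R(i\xi,r)$ is polynomially bounded as $r\to\infty$, for all large $\xi$ outside a discrete set. Then $R\equiv0$.
\end{thm}

\begin{proof}
The function $\mathcal Z=\Delta^{1/2}R$ solves
\begin{equation}\label{normal}
Z''+VZ=0,\qquad V=\frac{K^2+M^2-a^2-Q^2}{\Delta^2}-\frac{\mu^2r^2+\lambda}{\Delta}.
\end{equation}
The potential $V$ is holomorphic in $|r|>r_+$, and
\[
V=\omega^2-\mu^2+\frac{2b}{r}+O(r^{-2}),\qquad b=\omega(2M\omega-\qq)-M\mu^2 .
\]
We continue the solutions of \eqref{normal} from $(r_+,\infty)$ to the universal cover of $\{|r|>r_+\}$.

\textbf{Step 1: continuation of the outgoing condition.} Call $(\omega,k,\varphi)$ admissible if $\omega\in\cD$, $k^2=\omega^2-\mu^2$, $\varphi\in\R$ and $\im(ke^{i\varphi})>0$. By the theory of irregular singular points of rank one \cite[Chapter 7, \S2]{Ol}, equation \eqref{normal} then has a unique solution $Z_{k,\varphi}$ such that
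\begin{equation}\label{asy}
Z_{k,\varphi}(r)=e^{ikr}r^{\sigma}\big(1+O(1/r)\big),\qquad \sigma=\frac{ib}{k},\qquad |r|\to\infty,\quad|\arg r-\varphi|\leq\pi .
\end{equation}
Every solution that is not a multiple of $Z_{k,\varphi}$ grows exponentially on the ray $\arg r=\varphi$. The solution $Z_{k,\varphi}$ is unchanged by small variations of $\varphi$.

It also depends holomorphically on $\omega$. Indeed, on the ray $\arg r=\varphi$, the function $w=e^{-ikr}r^{-\sigma}Z_{k,\varphi}$ solves the Volterra equation
\[
w(r)=1-\int_r^\infty\Big(\int_r^se^{2ik(s-s')}(s/s')^{2\sigma}\,ds'\Big)V_*(s)w(s)\,ds,
\]
where $V_*=V-k^2-2b/r+\sigma(\sigma-1)/r^2=O(r^{-2})$. The inner integral is bounded because $\im(ke^{i\varphi})>0$. So the iteration converges locally uniformly in $\omega$.

By assumption, the Wronskian of $\mathcal Z$ and $Z_{k,0}$ vanishes at $\omega=i\xi$, $k=i(\xi^2+\mu^2)^{1/2}$, for all large $\xi$ outside a discrete set. By analytic continuation we obtain the following.
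\begin{itemize}
\item[$(*)$] $\mathcal Z(\omega,\cdot)$ is a multiple of $Z_{k,\varphi}$ whenever $\omega$ is not a pole and $(\omega,k,\varphi)$ can be joined to these triples by a continuous path of admissible triples.
\end{itemize}

\textbf{Step 2: the case $\mu>0$.} Move $\omega$ down the imaginary axis to $0$, and then along the real axis to $\mu-\varepsilon$, with $\varepsilon>0$ small. On this path we have $\arg k=\pi/2$ and we take $\varphi=0$. Next go to $\mu+\varepsilon$ along either half of the circle $|\omega-\mu|=\varepsilon$, taking $\varphi=\pi/2-\arg k$. The upper half ends at $(k,\varphi)=(k_0,\pi/2)$ and the lower half at $(-k_0,-\pi/2)$, where $k_0>0$.

By \eqref{asy}, the two resulting solutions behave like $e^{\pm ik_0r}r^{\pm ib/k_0}$ on the positive real axis, so they are independent. By $(*)$, $\mathcal Z(\mu+\varepsilon,\cdot)=0$ for all small $\varepsilon>0$. Hence $\mathcal Z\equiv0$.

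\textbf{Step 3: a trace identity when $\mu=0$.} From now on $\mu=0$, so that $k=\omega$ and $\sigma=i(2M\omega-\qq)$. Suppose that $\mathcal Z\not\equiv0$. Then $\mathcal Z(i\xi,\cdot)$ is defined and nonzero for all small $\xi>0$.

Move $\omega$ down the imaginary axis to such a point $i\xi$, and then around the origin along $\omega=i\xi e^{-i\varphi}$, $0\leq\varphi\leq2\pi$. These triples are admissible. By $(*)$, at $\omega=i\xi$ the solutions $Z_{k,0}$ and $Z_{k,2\pi}$ are proportional. On the other hand, the uniqueness in \eqref{asy} gives
\[
Z_{k,2\pi}(re^{2\pi i})=e^{2\pi i\sigma}Z_{k,0}(r).
\]
Thus $Z_{k,0}$ is an eigenvector of the monodromy $Z(r)\mapsto Z(re^{2\pi i})$. Comparing \eqref{asy} on the rays $\arg r=\pi$ and $\arg r=-\pi$ shows that the eigenvalue is $e^{2\pi i\sigma}$.

Let $T(\omega)$ be the monodromy matrix acting on Cauchy data at $r_2$. It is holomorphic in $\omega$, and $\det T=1$. We conclude that, for all $\omega$ near $0$,
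\begin{equation}\label{trace}
\tr T(\omega)=2\cosh\big(2\pi(2M\omega-\qq)\big).
\end{equation}
We show that this is impossible.

\textbf{Step 4: the case $\mu=0$, $\qq\neq0$.} At $\omega=0$ we have $\lambda=\ell(\ell+1)$ and
\[
V=\big(\qq^2-\ell(\ell+1)\big)r^{-2}+O(r^{-3}).
\]
So infinity is a regular singular point, with leading powers $r^{1/2\pm\nu}$, where $\nu^2=(\ell+\frac12)^2-\qq^2$. As $\nu$ is real or purely imaginary,
\[
\tr T(0)=-2\cos(2\pi\nu)\leq2<2\cosh(2\pi\qq).
\]
This contradicts \eqref{trace}.

\textbf{Step 5: the case $\mu=\qq=0$.} We first show that $T(0)=\mathrm{Id}$. At $\omega=0$,
\[
L^+=\Delta\pa_r^2+(\Delta'+2iam)\pa_r-\ell(\ell+1).
\]
This operator acts triangularly on polynomials, with diagonal entries $j(j+1)-\ell(\ell+1)$. So it annihilates a monic polynomial $\Pi$ of degree $\ell$. Moreover, $E=e^{-imr^\sharp}$ and $\Delta^{1/2}/r$ extend holomorphically to $|r|>r_+$ and tend to $1$ at infinity. Hence
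\[
Z_1=\Delta^{1/2}E^{-1}\Pi=r^{\ell+1}\big(1+O(1/r)\big)
\]
is a single-valued solution of \eqref{normal}. The Frobenius method at infinity gives a second single-valued solution $Z_2=r^{-\ell}(1+O(1/r))$. Thus $T(0)=\mathrm{Id}$.

By \eqref{lambda}, $\lambda=\ell(\ell+1)-2am\omega+O(\omega^2)$. Therefore
\[
V_1:=\pa_\omega V|_{\omega=0}=-\frac{2am(r^2+a^2)}{\Delta^2}+\frac{2am}{\Delta}=-\frac{2am(2Mr-Q^2)}{\Delta^2}=O(r^{-3}).
\]
By variation of constants, $T'(0)$ is conjugate to
\[
\frac1{Z_1Z_2'-Z_1'Z_2}\oint_{|r|=r_2}V_1\begin{pmatrix}Z_1Z_2&Z_2^2\\-Z_1^2&-Z_1Z_2\end{pmatrix}dr .
\]
The functions $V_1Z_1Z_2$ and $V_1Z_2^2$ are holomorphic in $|r|>r_+$ and are $O(r^{-2})$ at infinity. So the first row of this matrix vanishes, and $\det T'(0)=0$. Since $\det T=1$,
\[
2-\tr T(\omega)=\det\big(T(\omega)-\mathrm{Id}\big)=\omega^2\det T'(0)+O(\omega^3)=O(\omega^3).
\]
But \eqref{trace} gives $2-\tr T(\omega)=-16\pi^2M^2\omega^2+O(\omega^4)$. As $M>0$, this is a contradiction, and the proof is complete.
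\end{proof}

\begin{thebibliography}{99}

\bibitem{AAG} Y. Angelopoulos, S. Aretakis and D. Gajic, \emph{Late-time tails and mode coupling of linear waves on Kerr spacetimes}, Adv. Math. 417 (2023), 108939.

\bibitem{Ca} B. Carter, \emph{Hamilton--Jacobi and Schr\"odinger separable solutions of Einstein's equations}, Comm. Math. Phys. 10 (1968), 280--310.

\bibitem{CLMR} A. Castro, J. M. Lapan, A. Maloney and M. J. Rodriguez, \emph{Black hole scattering from monodromy}, Classical Quantum Gravity 30 (2013), 165005.

\bibitem{CH} S. Chandrasekhar and J. B. Hartle, \emph{On crossing the Cauchy horizon of a Reissner--Nordstr\"om black-hole}, Proc. Roy. Soc. London Ser. A 384 (1982), 301--315.

\bibitem{Ch} D. Christodoulou, \emph{The Formation of Black Holes in General Relativity}, European Mathematical Society, Z\"urich, 2009.

\bibitem{DS} M. Dafermos and Y. Shlapentokh-Rothman, \emph{Time-translation invariance of scattering maps and blue-shift instabilities on Kerr black hole spacetimes}, Comm. Math. Phys. 350 (2017), 985--1016.

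\bibitem{Fr1} A. T. Franzen, \emph{Boundedness of massless scalar waves on Reissner--Nordstr\"om interior backgrounds}, Comm. Math. Phys. 343 (2016), 601--650.

\bibitem{Fr2} A. T. Franzen, \emph{Boundedness of massless scalar waves on Kerr interior backgrounds}, Ann. Henri Poincar\'e 21 (2020), 1045--1111.

\bibitem{Gl} E. Gleeson, \emph{Linear instability of the Reissner--Nordstr\"om Cauchy horizon}, arXiv preprint, 2017.

\bibitem{Hi1} P. Hintz, \emph{Boundedness and decay of scalar waves at the Cauchy horizon of the Kerr spacetime}, Comment. Math. Helv. 92 (2017), 801--837.

\bibitem{Hi2} P. Hintz, \emph{A sharp version of Price's law for wave decay on asymptotically flat spacetimes}, Comm. Math. Phys. 389 (2022), 491--542.

\bibitem{HV} P. Hintz and A. Vasy, \emph{Analysis of linear waves near the Cauchy horizon of cosmological black holes}, J. Math. Phys. 58 (2017), 081509.

\bibitem{Ho71} L. H\"ormander, \emph{Uniqueness theorems and wave front sets for solutions of linear differential equations with analytic coefficients}, Comm. Pure Appl. Math. 24 (1971), 671--704.

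\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators I}, 2nd ed., Springer, Berlin, 1990.

\bibitem{Ka} T. Kato, \emph{Perturbation Theory for Linear Operators}, 2nd ed., Springer, Berlin, 1976.

\bibitem{KS} C. Kehle and Y. Shlapentokh-Rothman, \emph{A scattering theory for linear waves on the interior of Reissner--Nordstr\"om black holes}, Ann. Henri Poincar\'e 20 (2019), 1583--1650.

\bibitem{KV} C. Kehle and M. Van de Moortel, \emph{Strong cosmic censorship in the presence of matter: the decisive effect of horizon oscillations on the black hole interior geometry}, Anal. PDE 17 (2024), 1501--1592.

\bibitem{KRU} Y. Kian, Z. Rezig and G. Uhlmann, \emph{Inverse coefficient problem for the wave equation with nonlocal attenuation}, arXiv preprint, September 2026.

\bibitem{Le} E. W. Leaver, \emph{Spectral decomposition of the perturbation response of the Schwarzschild geometry}, Phys. Rev. D 34 (1986), 384--408.

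\bibitem{LO} J. Luk and S.-J. Oh, \emph{Proof of linear instability of the Reissner--Nordstr\"om Cauchy horizon under scalar perturbations}, Duke Math. J. 166 (2017), 437--493.

\bibitem{LOS} J. Luk, S.-J. Oh and Y. Shlapentokh-Rothman, \emph{A scattering theory approach to Cauchy horizon instability and applications to mass inflation}, Ann. Henri Poincar\'e 24 (2023), 363--411.

\bibitem{LS} J. Luk and J. Sbierski, \emph{Instability results for the wave equation in the interior of Kerr black holes}, J. Funct. Anal. 271 (2016), 1948--1995.

\bibitem{MZ} S. Ma and L. Zhang, \emph{Precise late-time asymptotics of scalar field in the interior of a subextreme Kerr black hole and its application in strong cosmic censorship conjecture}, Trans. Amer. Math. Soc. 376 (2023), 7815--7856.

\bibitem{MST} S. Mano, H. Suzuki and E. Takasugi, \emph{Analytic solutions of the Teukolsky equation and their low frequency expansions}, Progr. Theoret. Phys. 95 (1996), 1079--1096.

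\bibitem{Mc} J. M. McNamara, \emph{Instability of black hole inner horizons}, Proc. Roy. Soc. London Ser. A 358 (1978), 499--517.

\bibitem{Ol} F. W. J. Olver, \emph{Asymptotics and Special Functions}, Academic Press, New York, 1974.

\bibitem{PSV} F. Pasqualotto, Y. Shlapentokh-Rothman and M. Van de Moortel, \emph{The asymptotics of massive fields on stationary spherically symmetric black holes for all angular momenta}, arXiv preprint, 2023.

\bibitem{Pe} R. Penrose, \emph{Structure of space-time}, in: Battelle Rencontres, Benjamin, New York, 1968, 121--235.

\bibitem{Sh} Y. Shlapentokh-Rothman, \emph{Exponentially growing finite energy solutions for the Klein--Gordon equation on sub-extremal Kerr spacetimes}, Comm. Math. Phys. 329 (2014), 859--891.

\bibitem{Sj} J. Sj\"ostrand, \emph{Singularit\'es analytiques microlocales}, Ast\'erisque 95 (1982), 1--166.

\end{thebibliography}

\end{document}
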